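\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bs}{\backslash}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\sums}{\sideset{}{^{\ast}}\sum}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[The spectral large sieve for all Fourier coefficients]{The spectral large sieve for all Fourier coefficients on ${\rm GL}(3)$}
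\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We establish a sharp spectral large sieve inequality for the Fourier coefficients $A_{\pi}(n, m)$ of automorphic forms for ${\rm SL}_3(\Z)$, ordered by the product $nm$. It holds for every spectral ball of radius at least $1$, including balls that meet the walls of the Weyl chambers. For cusp forms we also obtain a bound of the same shape as the cubic large sieve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Linear forms in Fourier coefficients} A spectral large sieve inequality quantifies the orthogonality of Fourier coefficients of automorphic forms. For the modular group, the work of Deshouillers--Iwaniec \cite{DI} and Jutila \cite{Ju} gives a sharp inequality for every spectral interval of length at least $1$. On ${\rm GL}(3)$ there are more parameters: the Fourier coefficients carry two indices, and the spectrum lies in a plane in which its density is far from uniform. The purpose of this paper is an inequality that is sharp in all of them.

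Let $\pi$ run over the generic spectrum of $L^2({\rm SL}_3(\Z)\bs \mathbb{H}_3)$, that is, over Hecke--Maa{\ss} cusp forms, Eisenstein series induced from ${\rm GL}(2)$ cusp forms, and minimal Eisenstein series. We denote by $d\pi$ the measure in the spectral decomposition and by $\mu_{\pi} \in \mathfrak{a}_{\C}^{\ast} = \{\mu \in \C^3 \mid \mu_1 + \mu_2 + \mu_3 = 0\}$ the Langlands parameter, which is purely imaginary for tempered $\pi$. The Fourier coefficients $A_{\pi}(n, m) = \overline{A_{\pi}(m, n)}$ are normalized by $A_{\pi}(1, 1) = 1$, and $\lambda_{\pi}(n) = A_{\pi}(n, 1)$ are the Hecke eigenvalues. Finally, $\cN(\pi)$ is the normalizing factor of \cite[Section 3.1]{BB2}. For cusp forms it satisfies
\begin{equation}\label{weights}
\cN(\pi) \asymp \underset{s=1}{\rm res}\, L(s, \pi \times \tilde{\pi}) \ll (1 + \| \mu_{\pi} \|)^{\varepsilon}.
\end{equation}
Blomer and Buttcane \cite[Theorem 2]{BB}, improving on \cite{Bl, Y1}, proved
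\begin{equation}\label{BB}
\int_{T\Omega} \frac{1}{\cN(\pi)} \Bigl| \sum_{N \leq n \leq 2N} a_n \lambda_{\pi}(n)\Bigr|^2 d\pi \ll_{\Omega} (T^5 + T^2N)^{1+\varepsilon} \| a \|_2^2
\end{equation}
for a fixed compact set $\Omega \subseteq i\mathfrak{a}^{\ast}$ that avoids the walls of the Weyl chambers. For a ball of radius $1$ inside $T\Omega$ their method gives $T^3 + T^2N$, see \cite[Theorem 1.1]{Y2}.

Let $\mu_0 \in i\mathfrak{a}^{\ast}$ and $V \geq 1$ be arbitrary, and let $\cB$ be the set of $\pi$ such that $\| \mu_{\pi} - \mu_0 \| \leq V$ for some ordering of the entries of $\mu_{\pi}$. This set may contain non-tempered forms. Put
$$T = V + \| \mu_0\|, \qquad S = V + \min_{i \neq j} |\mu_{0, i} - \mu_{0, j}|, \qquad D = T^2SV^2.$$
Then $V \leq S \leq T$, and $D$ is the order of magnitude of the Plancherel volume of the ball.

\begin{theorem}\label{thm1} For all $\mu_0 \in i\mathfrak{a}^{\ast}$, $V, N \geq 1$ and all complex numbers $a_{n, m}$ we have
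\begin{equation}\label{main}
\int_{\cB} \frac{1}{\cN(\pi)} \Bigl| \sum_{nm \leq N} a_{n, m} A_{\pi}(n, m)\Bigr|^2 d\pi \ll_{\varepsilon} (TN)^{\varepsilon} (D + TVN) \| a \|_2^2.
\end{equation}
\end{theorem}

For $\mu_0 = 0$ and $V = T$ this reads
\begin{equation}\label{ball}
\int_{\| \mu_{\pi}\| \leq T} \frac{1}{\cN(\pi)} \Bigl| \sum_{nm \leq N} a_{n, m} A_{\pi}(n, m)\Bigr|^2 d\pi \ll (T^5 + T^2N)^{1+\varepsilon} \| a \|_2^2.
\end{equation}
Thus \eqref{BB} holds without a hypothesis on the walls, and it holds for all Fourier coefficients at no extra cost. Note that the indices are ordered by $nm$, and not by the larger quantity $nm^2$ of Rankin--Selberg theory. Previously a second index was removed by the Hecke relations and the Cauchy--Schwarz inequality \cite[Section 3]{Y2}. For $n \asymp m$ this leads to $T^5N^{1/2} + T^2N$ in place of \eqref{ball}.

Young \cite[Section 8]{Y2} asked for a direct extension of \eqref{BB} to two indices in the range $nm^2 \leq N$, and whether $T^2N$ can be replaced with $TN$ for balls of radius $1$. Theorem \ref{thm1} answers both questions. The next result shows that neither term in \eqref{main} can be lowered, whatever the position of the ball and the relative size of $n$ and $m$.

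\begin{prop}\label{lower} Suppose that $V$ exceeds a suitable absolute constant.\\
a) If $a$ is supported on $(1, 1)$, the left hand side of \eqref{main} is $\gg D \| a \|_2^2$.\\
b) Let $0 < \delta < 1$, let $T$ be large in terms of $\delta$, and let $N_1, N_2 \in \{1\} \cup [T^{\delta}, T^{1/\delta}]$. Then there is a non-zero sequence $a$ supported on $[N_1, 2N_1] \times [N_2, 2N_2]$ for which the left hand side of \eqref{main}, with $N = 4N_1N_2$, is $\gg_{\delta, \varepsilon} T^{1-\varepsilon}VN \| a \|_2^2$.
\end{prop}

\subsection{The cuspidal spectrum} As in \cite[Proposition 3]{BB}, the second lower bound is caused by Eisenstein series. For the cusp forms in a ball of radius $1$ away from the walls, and for $m=1$, Young \cite{Y2} obtained the bound $T^5 + N + T^2N^{2/3}$. He also pointed out an analogy with Heath-Brown's large sieve for cubic characters \cite{HB}. We obtain the exact counterpart of Heath-Brown's bound, for all balls and for two indices.

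\begin{theorem}\label{thm2} In the situation of Theorem \ref{thm1} we have
$$\sum_{\substack{\pi \in \cB\\ \pi \text{ {\rm cuspidal}}}} \frac{1}{\cN(\pi)} \Bigl| \sum_{nm \leq N} a_{n, m} A_{\pi}(n, m)\Bigr|^2 \ll_{\varepsilon} (TN)^{\varepsilon} \bigl(D + N + (DN)^{2/3}\bigr) \| a \|_2^2.$$
\end{theorem}

We do not claim that the term $(DN)^{2/3}$ is optimal. Since $a_{n, m}$ need not factorize, the theorems apply for instance to shifted convolution sums.

\begin{cor}\label{cor} For $1 \leq X \leq T^5$ we have
$$\frac{1}{T^5} \sum_{\substack{\| \mu_{\pi} \| \leq T\\ \pi \text{ {\rm cuspidal}}}} \Bigl| \sum_{n \leq X} \lambda_{\pi}(n) \overline{\lambda_{\pi}(n+1)} \Bigr|^2 \ll T^{\varepsilon} X \Bigl(1 + \min\Bigl(\frac{X^2}{T^3}, \frac{X^{4/3}}{T^{5/3}}\Bigr)\Bigr).$$
\end{cor}

This is square-root cancellation on average for $X \leq T^{3/2}$, and a power saving for $T^{\delta} \leq X \leq T^{5 - \delta}$.\\

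The proofs do not use the Kloosterman sums of the Kuznetsov formula. A suitable Poincar\'e series reduces the cuspidal part of \eqref{main} to the mean square of the Fourier coefficients of a single cuspidal function over a region in the space of flagged lattices. We treat the sum over $n$ by Parseval's identity and a system of overlapping Farey arcs. On each arc a Voronoi type identity, in the spirit of Miller and Schmid \cite{MS}, replaces $n$ with a dual variable that merges with $m$. A merging of this kind was used for cubic characters by de Faveri \cite[Section 1.3]{dF}.

What remains is a lattice point count, which is too large on lattices with a very short vector. These lattices do not occur in the region under consideration, so we can cut them away. The cut-off destroys cuspidality and creates polar terms in the Voronoi identity. However, the polar terms do not depend on the numerator of the Farey fraction, and the mean over the numerators is small enough to be absorbed. The test function in the Poincar\'e series is built in the Kirillov model, following ideas of Jana and Nelson \cite{JN, Ne}.\\

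We use the following \textbf{notation}. The value of $\varepsilon > 0$ may change from line to line, $m \sim M$ means $M \leq m < 2M$, and $\tau$ is the divisor function. A star restricts a sum to coprime residue classes. Given a parameter $Z \geq 2$, we call a quantity \emph{negligible} if it is $O_A(Z^{-A})$ for all $A$, and we write $X \pl Y$ if $X \ll_{\varepsilon, A} Z^{\varepsilon} Y + Z^{-A}$ for all $\varepsilon, A > 0$.

\section{Lattices and Fourier expansions}

\subsection{Coordinates} Let $G = {\rm SL}_3(\R)$ and $\Gamma = {\rm SL}_3(\Z)$. We identify $G$ with ${\rm GL}_3(\R)/\R^{\times}$, so that the matrix units $E_{ij}$ and the enveloping algebra $\mathfrak{U}$ of $\mathfrak{gl}_3$ act on $C^{\infty}(G)$ by right differentiation. Put
$$u_1(x) = 1 + xE_{12}, \qquad u_2(y) = 1 + yE_{23}, \qquad u_3(z) = 1 + zE_{13},$$
so that $u_1(x)u_2(y) = u_3(xy)u_2(y)u_1(x)$. Let $\iota_1, \iota_2$ be the embeddings of ${\rm SL}_2$ as the upper left and the lower right block, and let $\omega_i(c) = \iota_i\left(\begin{smallmatrix} 0 & -1/c\\ c & 0\end{smallmatrix}\right)$. Then
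\begin{equation}\label{bruhat}
\iota_i\begin{pmatrix} a & \ast\\ c & d\end{pmatrix} = u_i(a/c)\, \omega_i(c)\, u_i(d/c) \qquad (c \neq 0).
\end{equation}

For $g \in G$ let $v(g)$ be the last row of $g$ and $w(g)$ the first column of $g^{-1}$. They are primitive vectors in the mutually dual lattices $\Z^3g$ and $g^{-1}\Z^3$. Let $P = \{g \mid v(g) = v(1)\}$ and $Q = \{g \mid w(g) = w(1)\}$. The unipotent radicals of these groups are $U_P = u_2(\R)u_3(\R)$ and $U_Q = u_1(\R)u_3(\R)$, and $U = P \cap Q$ is the group of upper triangular unipotent matrices. We fix a Haar measure on $G$ and form quotient measures with respect to Lebesgue measure on unipotent groups and counting measure on discrete groups. If $g \in U \diag(a_1, a_2, a_3) {\rm SO}_3$ with $a_i > 0$, $a_1a_2a_3 = 1$, then
\begin{equation}\label{iwasawa}
a_1 = 1/|w(g)|, \qquad a_2 = |w(g)|/|v(g)|, \qquad a_3 = |v(g)|.
\end{equation}
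Our basic regions are the left $U$-invariant sets
$$\cR(r, s) = \{g \in G \mid r/2 < |v(g)| \leq r, \ s/2 < |w(g)| \leq s\}.$$

Let $\ell(g)$ be the length of a shortest non-zero vector of $\Z^3g$. Clearly $\ell(g) \geq \min(a_1, a_2, a_3)$. Let $\Theta_{\sigma}(g)$ and $\Theta'_{\sigma}(g)$ be the number of primitive vectors of length at most $\sigma$ in $g^{-1}\Z^3$ and $\Z^3g$ respectively. By Siegel's mean value formula, both have integral $O(\sigma^3)$ over $\Gamma \bs G$.

\begin{lemma}\label{count} a) A planar lattice of covolume $\Delta$ and minimum $\lambda_1$ has $O(1 + R^2/\Delta)$ primitive vectors of length at most $R$. If $R\lambda_1/\Delta$ is sufficiently large, then $\gg R^2/\Delta$ of them have length greater than $R/2$.\\
b) We have $\Theta_{\sigma}(g) \ll 1 + \sigma^2/\ell(g) + \sigma^3$.
\end{lemma}

\textbf{Proof.} Suppose that the lattice vectors of length at most $R$ span a space of dimension $d$, in which the lattice has covolume $\Delta'$. Then there are $O(R^d/\Delta')$ of them, and for $d=1$ only two are primitive. This gives both upper bounds, since the covolume of a rational plane of $g^{-1}\Z^3$ is the length of a primitive vector of $\Z^3 g$.

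For the lower bound let $\lambda_2 \asymp \Delta/\lambda_1$ be the second minimum. The number of vectors of length at most $R$ that are divisible by $d$ and not parallel to a fixed shortest vector is $\pi R^2/(d^2\Delta) + O(R/(d\lambda_1))$ for $d \leq R/\lambda_2$, and zero otherwise. By M\"obius inversion the number of primitive vectors of length at most $R$ is
$$\frac{\pi R^2}{\zeta(2)\Delta}\Bigl(1 + O\Bigl(\frac{\lambda_2}{R}\log \frac{R}{\lambda_2}\Bigr)\Bigr).$$
We apply this with $R$ and $R/2$. \hfill $\square$

\subsection{Fourier coefficients} Let $\phi$ be a smooth bounded function on $\Gamma\bs G$. For $n, m \in \Z$ put
$$\phi_{n, m}(g) = \int_{U(\Z)\bs U} \phi(ug) e(-nu_{12} - mu_{23})\, du,$$
and
$$\phi_m(g) = \sum_{n \in \Z} \phi_{n, m}(g) = \int_0^1\int_0^1 \phi(u_3(z)u_2(y)g)e(-my)\, dy\, dz.$$
We have
\begin{equation}\label{parseval}
\begin{split}
\sum_{l \geq 1}\sum_{k \neq 0} \int_{U\bs \{|w| \leq \sigma\}} |\phi_{l, k}|^2 & \leq \int_{\Gamma\bs G} \Theta_{\sigma}|\phi|^2,\\
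\sum_{m \geq 1}\sum_{n \neq 0} \int_{U\bs \{|v| \leq \sigma\}} |\phi_{n, m}|^2 & \leq \int_{\Gamma\bs G} \Theta'_{\sigma}|\phi|^2,
\end{split}
\end{equation}
with equality if $\phi$ is cuspidal. This is the usual Rankin--Selberg unfolding. In the first line, the right hand side is the integral of $|\phi|^2$ over $Q(\Z)\bs \{|w| \leq \sigma\}$. We apply Parseval's identity along $U_Q$. The non-zero frequencies form the ${\rm SL}_2(\Z)$-orbits of $(l, 0)$, $l \geq 1$, and after unfolding we apply Parseval's identity along $u_2(\R)$. The terms that have been dropped vanish for cuspidal $\phi$. The second line is analogous.

For $W \in C^{\infty}(G)$ and $X \in \mathfrak{U}$ we define the left derivative $L(X)W(g) = ((\Ad(g^{-1})X)W)(g)$, and we write $L_{ij} = L(E_{ij})$. If $W(ug) = e(nu_{12} + mu_{23})W(g)$ for $u \in U$, then
\begin{equation}\label{left}
\begin{gathered}
L(E_{12}X)W = 2\pi i n\, L(X)W, \qquad L(E_{23}X)W = 2\pi i m\, L(X)W,\\ L(E_{13}X)W = 0.
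\end{gathered}
\end{equation}

\begin{lemma}\label{cubic} There are elements $\cD_{\alpha}, \cD^{\ast}_{\alpha} \in \mathfrak{U}$, indexed by the monomials of degree $3$ in three variables, such that
\begin{align*}
(2\pi i)^3 nm^2 \phi_{n, m}(g) &= \sum_{\alpha} v(g)^{\alpha} (\cD_{\alpha}\phi)_{n, m}(g), \\ (2\pi i)^3 n^2m\, \phi_{n, m}(g) &= \sum_{\alpha} w(g)^{\alpha} (\cD^{\ast}_{\alpha}\phi)_{n, m}(g).
\end{align*}
For every $\lambda \in \C$, each of them is a linear combination, with coefficients independent of $\lambda$, of products of three factors $E_{ij} - \lambda\delta_{ij}$ of which at most two have $i = 2$.
\end{lemma}

\textbf{Proof.} View $\mathbf{E} = (E_{ij})$ as a matrix over the symmetric algebra of $\mathfrak{gl}_3$. For a column vector $\xi$ put $p(\xi) = -\det(\xi, \mathbf{E}\xi, \mathbf{E}^2\xi)$ and $p^{\ast}(\xi) = \det(\xi, \mathbf{E}^{t}\xi, (\mathbf{E}^{t})^2\xi)$. Let $\cD_{\alpha}$ and $\cD_{\alpha}^{\ast}$ be the symmetrizations of the coefficients of $\xi^{\alpha}$. Both polynomials are invariant under $\mathbf{E} \mapsto \mathbf{E} - \lambda$. They vanish on matrices of rank one, in particular on matrices supported in the second row. This gives the last assertion.

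Applied entry by entry, $\Ad(g^{-1})$ maps $\mathbf{E}$ to $g^{-t}\mathbf{E}g^t$. Hence $p(v(g)^t)$ and $p^{\ast}(w(g))$ are the images under $\Ad(g^{-1})$ of
\begin{align*}
p(v(1)^t) &= E_{12}E_{23}^2 + (E_{11} - E_{22})E_{13}E_{23} - E_{21}E_{13}^2,\\
p^{\ast}(w(1)) &= E_{12}^2E_{23} + (E_{33} - E_{22})E_{12}E_{13} - E_{32}E_{13}^2.
\end{align*}
Their symmetrizations are congruent to $E_{12}E_{23}^2$ and $E_{12}^2E_{23}$ modulo $E_{13}\mathfrak{U}$. Symmetrization commutes with $\Ad$, so the identities follow from \eqref{left}. \hfill $\square$\\

In the rest of this section and in the next two we fix $B \geq 1$, on which implied constants may depend, and a parameter $Z \geq 2$. The numbers $r, s, \sigma, \rho$ lie in $[Z^{-B}, Z^B]$, and $M, C$ lie in $[1, Z^B]$. We call $\phi$ \emph{admissible} if all its right derivatives are bounded, and those of order at most $3$ are $O(Z^B)$. For such $\phi$, Lemma \ref{cubic} and \eqref{parseval} give
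\begin{equation}\label{tail}
\begin{split}
\sum_{l \geq 1}\sum_{|k| > K} |k| \int_{U\bs \{|w| \leq \sigma\}} |\phi_{l, k}|^2 &\ll K^{-1}\sigma^9 Z^{2B},\\
\sum_{m \geq 1}\sum_{|n| > K} |n| \int_{U\bs \{|v| \leq \sigma\}} |\phi_{n, m}|^2 &\ll K^{-1}\sigma^9 Z^{2B}.
\end{split}
\end{equation}
Taking for $K$ a large power of $Z$, we see that a weight $\tau(|k|)$ or $\tau(|n|)$ in such sums costs only a factor $Z^{\varepsilon}$ and a negligible error.

\section{A mean value at rational points}

For $m, c \geq 1$ we consider the variance
\begin{equation}\label{variance}
\mathcal{V}_{m, c}(g) = \min_{\zeta \in \C} \sums_{a \, (c)} \bigl|\phi_m(u_1(a/c)\omega_1(c)g) - \zeta\bigr|^2,
\end{equation}
which is a function on $U_P\bs G$. The point of the next result is the factor $M$ in the denominator.

\begin{prop}\label{key} For admissible $\phi$ we have
$$\sum_{m \sim M}\sum_{c \leq C} \int_{U_P \bs \cR(r, \sigma)} \mathcal{V}_{m, c}(g)\, dg \pl \Bigl(1 + \frac{r^2}{\sigma M}\Bigr)\int_{\Gamma\bs G} \Theta_{\sigma}|\phi|^2.$$
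The left hand side depends only on the restriction of $\phi$ to $\cR(r, \sigma)$. If $\phi$ is cuspidal, the bound also holds with the minimum in \eqref{variance} replaced by the value at $\zeta = 0$.
\end{prop}

\textbf{Proof.} We first derive a Voronoi type identity. Let $a\bar{a} \equiv 1 \pmod{c}$ and $\gamma = \iota_1\left(\begin{smallmatrix} a & \ast\\ c & \bar{a}\end{smallmatrix}\right) \in \Gamma$. By \eqref{bruhat} we have $u_1(a/c)\omega_1(c) = \gamma u_1(-\bar{a}/c)$. Conjugation by $\gamma$ turns the character $e(my)$ of $U_P$ into $e(m(cz + \bar{a}y))$. After a shift in $z$ we obtain
\begin{equation}\label{step1}
\phi_m(u_1(a/c)\omega_1(c)g) = \int_0^1\int_0^1 \phi\bigl(u_3(z)u_1(-\bar{a}/c)u_2(y)g\bigr) e(-mcz)\, dz\, dy.
\end{equation}
This involves only the values of $\phi$ on $Ug$, which proves the second assertion.

Next we expand the integrand along $u_1(\R)$. The right hand side of \eqref{step1} becomes
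$$\sum_{\xi \in \Z} e\Bigl(-\frac{\xi\bar{a}}{c}\Bigr) \int_0^1 \widehat{\phi}(\xi, mc; u_2(y)g)\, dy,$$
where $\widehat{\phi}(\xi, \nu; g) = \int_0^1\int_0^1 \phi(u_1(x)u_3(z)g)e(-\xi x - \nu z)\, dx\, dz$. Write $\xi = lb$ and $mc = lq$ with $l \geq 1$ and $(b, q) = 1$, and let $\gamma' = \iota_2\left(\begin{smallmatrix} b & \ast\\ q & d\end{smallmatrix}\right) \in \Gamma$. Conjugation by $\gamma'$ shows that
$$\widehat{\phi}(\xi, mc; g) = \widehat{\phi}(l, 0; \gamma'^{-1}g) = \sum_{k \in \Z} \phi_{l, k}\bigl(u_2(-d/q)\omega_2(q)^{-1}u_2(-b/q)g\bigr).$$
Summing $b$ over a residue class modulo $q$ extends the $y$-integral to the real line. Hence
\begin{equation}\label{voronoi}
\begin{split}
&\phi_m(u_1(a/c)\omega_1(c)g)\\
&\qquad = \sum_{lq = mc}\ \sums_{d\, (q)} e\Bigl(-\frac{l\bar{d}\bar{a}}{c}\Bigr) \int_{\R} \sum_{k\in \Z} \phi_{l, k}\bigl(u_2(-d/q)\omega_2(q)^{-1}u_2(y)g\bigr)\, dy.
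\end{split}
\end{equation}
Integration by parts along $u_1(\R)$ shows that $\widehat{\phi}(l, 0; \cdot)$ and $\phi_{l, 0}$ are $O_{\phi, A}((a_2/a_1)^A)$ for all $A \geq 0$, and $a_2/a_1 = |w|^2/|v|$. On the line of integration, $w$ is constant and $|v|$ grows linearly. So the term $k = 0$ and the sum over $k \neq 0$ both decay rapidly in $y$, and we may separate them.

Write $l/c = l_1/c_1$ in lowest terms. Then $l_1 \mid m$ and $q = c_1m/l_1$. The function $\phi_{l, 0}$ is left invariant under $u_2(\R)$, so for $k = 0$ the sum over $d$ is a Ramanujan sum that does not depend on $a$. We choose for $\zeta$ the total contribution of $k = 0$. It is zero if $\phi$ is cuspidal.

Put
$$X_{l, h} = \sum_{k \neq 0,\ h \mid k} \phi_{l, k}, \qquad Y_b(g) = \sums_{\substack{d\, (q)\\ d \equiv b\, (c_1)}} X_{l, 1}\bigl(u_2(-d/q)\omega_2(q)^{-1}g\bigr).$$
We apply the Cauchy--Schwarz inequality to the sum over $l$ in \eqref{voronoi} and let $\bar{a}$ run over all classes modulo $c$. This gives
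$$\sums_{a \, (c)} \bigl|\phi_m(u_1(a/c)\omega_1(c)g) - \zeta\bigr|^2 \leq \tau(mc)\, c \sum_{l \mid mc}\ \sums_{b\, (c_1)} \Bigl|\int_{\R} Y_b(u_2(y)g)\, dy\Bigr|^2.$$
Since $Y_b(u_1(x)u_3(z)g) = e(mcz)Y_b(g)$, replacing $g$ with $u_1(x)g$ multiplies the last integrand by $e(-mcxy)$. Plancherel's theorem therefore gives
$$\int_{U_P\bs \cR(r, \sigma)} \Bigl|\int_{\R} Y_b(u_2(y)g)\, dy\Bigr|^2 dg = \frac{1}{mc}\int_{U_Q\bs \cR(r, \sigma)} |Y_b(g)|^2 dg.$$
Removing the condition $(d, q) = 1$ by M\"obius inversion, we find
$$Y_b(g) = \sum_{\substack{jh = m/l_1\\ (j, c_1) = 1}} \mu(j)\, h\, X_{l, h}\Bigl(u_2\Bigl(-\frac{b\bar{j}}{c_1h}\Bigr)\omega_2(q)^{-1}g\Bigr), \qquad j\bar{j} \equiv 1 \ (c_1).$$
We apply the Cauchy--Schwarz inequality to the sum over $j$ and replace $b$ with $bj$. The numbers $l, l_1, h, j, c_1$ determine $m = jhl_1$ and $c = c_1l/l_1$. Hence the quantity to be estimated is
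\begin{equation}\label{collect}
\pl \sum_{l \leq 2MC}\ \sum_{l_1 \mid l}\ \sum_{jh \leq 2M} \frac{h^2}{M}\, \mathcal{T}(l, h, j),
\end{equation}
where
$$\mathcal{T}(l, h, j) = \sum_{c_1 \geq 1}\ \sums_{b\, (c_1)} \int_{U_Q\bs \cR(r, \sigma)} \Bigl|X_{l, h}\Bigl(u_2\Bigl(-\frac{b}{c_1h}\Bigr)\omega_2(jhc_1)^{-1}g\Bigr)\Bigr|^2 dg.$$

We take the argument $g'$ of $X_{l, h}$ as a new variable. This preserves the measure on $U_Q \bs G$, and
$$w(g) = w(g'), \qquad v(g) = j \cdot (0, c_1h, b)g'.$$
The function $X_{l, h}$ is left invariant under $u_2(1/h)$, and replacing $g'$ with $u_2(1/h)g'$ has the same effect on $v(g)$ as replacing $b$ with $b + c_1$. Thus $\mathcal{T}(l, h, j)$ is at most the integral of
$$|X_{l, h}(g')|^2\, \#\bigl\{(c_1, b) \in \Z^2 \text{ coprime} : |(0, c_1h, b)g'| \leq r/j\bigr\}$$
over $U_Qu_2(h^{-1}\Z)\bs \{\sigma/2 < |w| \leq \sigma\}$. Here we count primitive vectors in a planar lattice of covolume $h|w(g')|$. By Lemma \ref{count}a) and Parseval's identity,
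$$\mathcal{T}(l, h, j) \ll \Bigl(1 + \frac{r^2}{j^2h\sigma}\Bigr)\frac{1}{h}\sum_{k \neq 0,\ h \mid k}\ \int_{U\bs \{|w| \leq \sigma\}} |\phi_{l, k}|^2.$$
After summing over $j \leq 2M/h$, we conclude that \eqref{collect} is
$$\pl \Bigl(1 + \frac{r^2}{\sigma M}\Bigr)\sum_{l \geq 1}\sum_{k \neq 0}\tau(|k|)\int_{U\bs \{|w| \leq \sigma\}} |\phi_{l, k}|^2.$$
The proposition follows from \eqref{tail} and \eqref{parseval}. \hfill $\square$

\section{A Farey dissection}

In this section we estimate
$$\mathcal{I}(r, s) = \sum_{m \sim M}\sum_{n \neq 0}\int_{U\bs \cR(r, s)} |\phi_{n, m}|^2.$$

\begin{prop}\label{farey} Let $\phi$ be admissible and cuspidal, and let $\rho \geq r^{1/2} + r/s$. Then
$$\mathcal{I}(r, s) \pl \Bigl(1 + r\rho + \frac{r^3}{M}\Bigr)\| \phi \|_2^2 + \sup_{\frac{r}{2s} \leq \sigma < \frac{r}{2\rho}} \Bigl(1 + \frac{r^2}{\sigma M}\Bigr)\int_{\Gamma\bs G}\Theta_{\sigma}|\phi|^2.$$
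In particular, the second term is absent if $\rho \geq s$.
\end{prop}

\textbf{Proof.} Fix a small $\delta > 0$. Enlarging $Z$ if necessary, we may assume that $Z$ is large in terms of $\delta$. Since $\phi_{0, m} = 0$, we have
$$\mathcal{I} := \mathcal{I}(r, s) = \sum_{m \sim M}\int_{U_Pu_1(\Z)\bs \cR(r, s)} |\phi_m(g)|^2 dg,$$
and this is finite by \eqref{parseval}. To $g \in \cR(r, s)$ we attach the planar lattice
$$\Lambda(g) = \{g^{-1}(a, c, 0)^t \mid a, c \in \Z\}$$
of covolume $|v(g)| \asymp r$. We call $g$ \emph{major} if $\Lambda(g)$ has a non-zero vector of length at most $Z^{-\delta}r/\rho$, and \emph{minor} otherwise. Accordingly $\mathcal{I} = \mathcal{I}_{\rm maj} + \mathcal{I}_{\rm min}$.

Let $\mathcal{J}(\sigma)$ be the same expression as $\mathcal{I}$, but with $g$ weighted by the number of coprime pairs $(a, c)$ with $c \geq 1$ and $\sigma/2 < |g^{-1}(a, c, 0)^t| \leq \sigma$. Unfolding the sum over $a$ and replacing $g$ with $u_1(a/c)g$ gives
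\begin{equation}\label{J}
\mathcal{J}(\sigma) = \sum_{m \sim M}\sum_{c \geq 1}\int_{U_P\bs \cR_c}\ \sums_{a\, (c)}|\phi_m(u_1(a/c)g)|^2 dg, 
\end{equation}
where $\cR_c = \cR(r, s) \cap \omega_1(c)\cR(r, \sigma)$. We represent $U_P \bs G$ by $g = u_1(\beta)g_0$ with $g_0 \in \diag(a_1, a_2, a_3){\rm SO}_3$. On $\cR_c$ we have $c(\beta^2a_1^{-2} + a_2^{-2})^{1/2} \leq \sigma$, so by \eqref{iwasawa}
\begin{equation}\label{arcs}
c \ll \sigma s/r, \qquad |\beta| \ll \sigma/(cs).
\end{equation}

\textbf{The major arcs.} The primitive vectors of $\Lambda(g)$ with $c = 0$ are $\pm w(g)$, and their length exceeds $s/2 > Z^{-\delta}r/\rho$. Hence for major $g$ the shortest vector has $c \neq 0$, and so its length is at least $1/a_2 \geq r/(2s)$. It follows that $\mathcal{I}_{\rm maj} \leq \sum_{\sigma}\mathcal{J}(\sigma)$, where $\sigma$ runs over the $O(\log Z)$ numbers $2^{-i}Z^{-\delta}r/\rho \geq r/(2s)$, $i \geq 0$. In \eqref{J} we replace $g$ with $\omega_1(c)g$ and apply the cuspidal case of Proposition \ref{key}. This produces the second term in the asserted bound.

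\textbf{The minor arcs.} Let $R = Z^{2\delta}\rho$, so that $R^2/r \geq Z^{4\delta}$. By Lemma \ref{count}a) the weight in $\mathcal{J}(R)$ is $\gg R^2/r$ at every minor $g$. We split the sum over $a$ in \eqref{J} into its variance and the contribution of its mean. This gives
\begin{equation}\label{minor}
\mathcal{I}_{\rm min} \ll \frac{r}{R^2}\mathcal{J}(R) \leq \frac{r}{R^2}(\mathcal{J}_1 + \mathcal{J}_2),
\end{equation}
where $\mathcal{J}_1$ is the left hand side of Proposition \ref{key} with $\sigma = R$ and $C \ll Rs/r$, and
$$\mathcal{J}_2 = \sum_{m \sim M}\sum_{c \leq C}\frac{1}{\varphi(c)}\int_{U_P\bs \cR_c}\Bigl|\sums_{a\, (c)}\phi_m(u_1(a/c)g)\Bigr|^2 dg.$$

We begin with $\mathcal{J}_2$. Fix $m$ and $g_0$, and put $b_n = \phi_{n, m}(g_0)$. The inner sum equals
$$\sum_{d \mid c} d\mu(c/d)\sum_{d \mid n} b_ne(n\beta),$$
and the last sum has period $1/d$ in $\beta$. By \eqref{arcs}, the sum over $c$ and the integral over $\beta$ contribute
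$$\ll Z^{\varepsilon}\sum_{c \leq C}\frac{1}{c}\sum_{d \mid c}d^2\Bigl(\frac{R}{cs} + \frac{1}{d}\Bigr)\sum_{d \mid n}|b_n|^2 \ll Z^{\varepsilon}\Bigl(1 + \frac{R}{s}\Bigr)\sum_{n \neq 0}\tau(|n|)|b_n|^2.$$
By \eqref{tail} we get $\mathcal{J}_2 \pl (1 + R/s)\mathcal{I}$. The hypothesis on $\rho$ gives $rR^{-2}(1 + R/s) \leq 2Z^{-2\delta}$. Hence $\mathcal{J}_2$ contributes at most $\mathcal{I}/2$ to $\mathcal{I}_{\rm min}$, up to a negligible error, and we absorb this term into the left hand side.

We turn to $\mathcal{J}_1$. By \eqref{iwasawa} and $R^2 \geq r$, we have $\ell(g) \geq \ell_0 := \frac{1}{2}\min(r, 1/R)$ on $\cR(r, R)$. Convolve the characteristic function of $\{\ell \geq \ell_0/2\}$ on the right with a fixed smooth probability density of small support near the identity. The result is a function $\chi : \Gamma\bs G \rightarrow [0, 1]$ with derivatives $O(1)$ that equals $1$ for $\ell \geq \ell_0$ and vanishes for $\ell \leq \ell_0/4$. By Proposition \ref{key}, $\mathcal{J}_1$ does not change if we replace $\phi$ with the admissible function $\chi\phi$. On the support of $\chi$, Lemma \ref{count}b) gives $\Theta_R \ll R^2/r + R^3$. Therefore
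$$\frac{r}{R^2}\mathcal{J}_1 \pl \Bigl(1 + \frac{r^2}{RM}\Bigr)(1 + rR)\| \phi\|_2^2 \ll Z^{2\delta}\Bigl(1 + r\rho + \frac{r^3}{M}\Bigr)\| \phi\|_2^2,$$
where we used $r^2/R \leq rR$. Since $\delta$ is arbitrary, the proof is complete. \hfill $\square$

\section{Eisenstein series}\label{eis}

\subsection{The upper bound} Here we prove \eqref{main} for the continuous spectrum. Let $Z = 2TN$. An Eisenstein series is induced from a number $t \in \R$ and a ${\rm GL}(2)$ form with spectral parameter $t'$ and Hecke eigenvalues $\lambda(d)$. The latter is either a cusp form $u_j$ with $t' = t_j$, or an Eisenstein series with $\lambda(d) = \sum_{d'd'' = d}(d'/d'')^{it'}$. Up to constants, $d\pi$ is $\sum_j dt$ or $dt'\, dt$, and
$$\mu_{\pi} = (2it, -it + it', -it - it').$$
For $\pi \in \cB$ the numbers $t, t'$ are $O(T)$ and lie in $O(1)$ intervals of length $V$. The factor $\cN(\pi)$ is a constant multiple of $L(1, \Ad^2u_j)|L(1 + 3it, u_j)|^2$ or of $\prod_{i < j}|\zeta(1 + \mu_i - \mu_j)|^2$, see \cite[Section 3.1]{BB2}. By the standard bounds at the edge of the critical strip \cite{HL, HR}, it is $T^{o(1)}$ in the first case and $\gg T^{-\varepsilon}$ in the second.

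The coefficient $A_{\pi}(p^i, p^j)$ is the Schur polynomial of the partition $(i + j, j, 0)$ in the Satake parameters. The branching rule from ${\rm GL}(3)$ to ${\rm GL}(2) \times {\rm GL}(1)$ therefore gives
\begin{equation}\label{branch}
A_{\pi}(n, m) = \sum_{d_1k_1 = n}\ \sum_{d_2k_2 = m}\lambda(d_1d_2)\Bigl(\frac{d_2}{d_1}\Bigr)^{it}\Bigl(\frac{k_1}{k_2}\Bigr)^{2it}.
\end{equation}

Let $J \subseteq [-O(T), O(T)]$ be an interval of length $O(V)$. We need two mean value estimates. The first is
\begin{equation}\label{mv1}
\int_J\Bigl|\sum_{k_1k_2 \leq K}c_{k_1, k_2}\Bigl(\frac{k_1}{k_2}\Bigr)^{it}\Bigr|^2 dt \ll K^{\varepsilon}(VK^{1/2} + K)\| c\|_2^2.
\end{equation}
To see this, restrict to $(k_1, k_2) \sim F \leq K^{1/2}$. Then each ratio $k_1/k_2$ occurs $O(F)$ times, and the logarithms of distinct ratios are $\gg F^2/K$ apart. The mean value theorem for well-spaced frequencies gives the factor $F(V + K/F^2)$. The second estimate is Jutila's large sieve \cite{Ju}:
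\begin{equation}\label{mv2}
\sum_{t_j \in J}\Bigl|\sum_{d \leq Y}c_d\lambda_j(d)\Bigr|^2 \ll (TY)^{\varepsilon}(TV + Y)\| c\|_2^2.
\end{equation}
Its analogue for the integral over $t' \in J$ follows from \eqref{mv1}, since $VY^{1/2} \leq V^2 + Y$.

We insert \eqref{branch} into \eqref{main} and restrict to $d_1d_2 \sim Y$. For each $t$ we apply \eqref{mv2} or its analogue to the variable $d = d_1d_2$. We then apply the Cauchy--Schwarz inequality to the factorizations of $d$, and \eqref{mv1} to the integral over $t$. Hence the Eisenstein series contribute at most $Z^{\varepsilon}\| a\|_2^2$ times
$$\max_{1 \leq Y \leq N}(TV + Y)\Bigl(V\Bigl(\frac{N}{Y}\Bigr)^{1/2} + \frac{N}{Y}\Bigr) \ll TV^2N^{1/2} + TVN \ll TV^3 + TVN.$$
As $TV^3 \leq D$, this is the required bound.

\subsection{Proof of Proposition \ref{lower}} a) By \cite[Theorem 1]{Bl}, there is a constant $K$ such that for all sufficiently large $T_1, T_2$ the sum of $\cN(\pi)^{-1}$ over the cusp forms with $|\mu_1 - \mu_2 - 3iT_1| \leq K$ and $|\mu_2 - \mu_3 - 3iT_2| \leq K$ is $\asymp T_1T_2(T_1 + T_2)$. For large $V$ our ball contains $\gg V^2$ disjoint boxes of this kind with $T_1T_2(T_1 + T_2) \gg T^2S$.

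b) We order $\mu_0 = (2it_0, -it_0 + it_1, -it_0 - it_1)$ such that the first entry lies between the other two and $t_1 \geq 0$. Then $t_1 + V \asymp T$. The Eisenstein series attached to $|t - t_0| \leq 1/10$ and an even cusp form $u_j$ with $t_1 \leq t_j \leq t_1 + V/2$ belong to $\cB$. The number of even forms with $t_j \leq X$ is $X^2/24 + cX\log X + O(X)$ for a constant $c$, see \cite{Ve}. Hence there are $\gg TV$ such $u_j$.

For $i = 1, 2$ let $\mathcal{Q}_i = \{1\}$ if $N_i = 1$, and otherwise let $\mathcal{Q}_i$ be the set of primes $p \sim N_i$ with $p \equiv (-1)^i \pmod{4}$. Put $a_{p, q} = (p/q)^{-2it_0}$ on $\mathcal{Q}_1 \times \mathcal{Q}_2$. By \eqref{branch}, the linear form in \eqref{main} equals $F_1\overline{F_2}$, where $F_i = 1$ if $N_i = 1$, and otherwise
$$F_i = \sum_{p \in \mathcal{Q}_i}p^{2i(t - t_0)} + \sum_{p \in \mathcal{Q}_i}\lambda_j(p)p^{-it - 2it_0}.$$
The first sum has modulus at least $|\mathcal{Q}_i|/2$. For each $t$, \eqref{mv2} shows that the second sum exceeds $|\mathcal{Q}_i|/4$ in modulus for only $O(T^{\varepsilon}(TV/N_i + 1)) = o(TV)$ forms $u_j$. So the left hand side of \eqref{main} is
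$$\gg T^{1 - \varepsilon}V|\mathcal{Q}_1|^2|\mathcal{Q}_2|^2 \gg T^{1 - \varepsilon}VN_1N_2\| a\|_2^2,$$
as required. \hfill $\square$

\section{Choice of test function}

Let $\pi$ be the representation of $G$ generated by a Hecke--Maa{\ss} cusp form, and let $\psi(u) = e(u_{12} + u_{23})$. The functions $W = \phi_{1, 1}$, for smooth $\phi \in \pi$, form the Whittaker model of $\pi$, and\footnote{Other conventions replace $A_{\pi}(n, m)$ with $A_{\pi}(m, n)$, or $\mu_{\pi}$ with $-\mu_{\pi}$. The theorems are invariant under both changes.}
\begin{equation}\label{hecke}
\phi_{n, m}(g) = \frac{A_{\pi}(n, m)}{nm}W(\mathbf{d}_{n, m}g), \qquad \mathbf{d}_{n, m} = (nm^2)^{-1/3}\diag(nm, m, 1)
\end{equation}
for $n, m \geq 1$. We embed ${\rm GL}_2(\R)$ in $G$ by $h \mapsto \diag(h, 1)$ and put
$$\| W\|^2 = \int_{u_1(\R)\bs {\rm GL}_2(\R)}|W(h)|^2 dh.$$
We use two standard facts.
\begin{enumerate}
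\item[(i)] This norm is $G$-invariant, and $\| \phi\|_2^2$ is an absolute constant times $\| W\|^2\, {\rm res}_{s=1}L(s, \pi\times\tilde{\pi})$, see \cite{JS, Ba}. Hence $\| \phi\|_2^2 \asymp \cN(\pi)\| W\|^2$.
\item[(ii)] Every smooth function on ${\rm GL}_2(\R)$ that transforms by $\psi$ under $u_1(\R)$ and has compact support modulo $u_1(\R)$ is the restriction of some $W$, see \cite[Proposition 5]{Ja}.
\end{enumerate}

From now on we write $H = TV$, so that $S \leq H$ and $D = H^2S$.

\begin{lemma}\label{test} There is a function $f \in C^{\infty}(G)$ with $f(ug) = \psi(u)f(g)$, compactly supported modulo $U$ and of norm $1$ in $L^2(U\bs G)$, with the following properties.\\
a) For every cuspidal $\pi \in \cB$ there is $W \neq 0$ in its Whittaker model with $$\Bigl|\int_{U\bs G}W\bar{f}\Bigr|^2 \gg D^{-1}\| W\|^2.$$
b) On the support of $f$ we have $|v| \asymp D^{-1/3}$ and $|w| \asymp D^{1/3}/(HS)$.\\
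c) If $X$ is a product of $i$ matrix units and $\cD$ is a product of $j$ of the elements $\cD_{\alpha}, \cD_{\alpha}^{\ast}$, then $\| X\cD f\|_{\infty} \ll_{i, j} H^{i + 2}D^j$.
\end{lemma}

\textbf{Proof.} We order $\mu_0$ such that $|\mu_{0, 1} - \mu_{0, 3}| \leq S$. Write $t = \diag(t_1, t_2, 1)$, $t^{\mu_0} = t_1^{\mu_{0, 1}}t_2^{\mu_{0, 2}}$ and $\bar{u}(x, y, z) = 1 + xE_{21} + yE_{32} + zE_{31}$. In the coordinates $t\bar{u}(x, y, z)$ on the lower triangular group we have
\begin{equation}\label{fields}
\begin{gathered}
L_{11} = t_1\partial_{t_1}, \qquad L_{22} = t_2\partial_{t_2}, \qquad L_{33} = -L_{11} - L_{22},\\
L_{21} = (t_1/t_2)\partial_x, \qquad L_{32} = t_2(\partial_y + x\partial_z), \qquad L_{31} = t_1\partial_z.
\end{gathered}
\end{equation}
Fix a non-zero smooth function $\beta \geq 0$ with support in $[-1, 1]$. Define $W_0$ on ${\rm GL}_2(\R)$ by
$$W_0(u_1(x')t\bar{u}(x, 0, 0)) = e(x')\, t^{\mu_0}\beta(\log t_1)\beta(\log t_2)\beta(Hx) \qquad (t_1, t_2 > 0)$$
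and by zero elsewhere. Let $\pi \in \cB$ be cuspidal with parameter $\mu$, $\| \mu - \mu_0\| \leq V$. By (ii) we can choose $W$ with restriction $W_0$. Then $\| W\|^2 \asymp 1/H$. We claim that
\begin{equation}\label{invariance}
\| E_{32}W\| \ll H\| W\|, \qquad \| E_{31}W\| \ll HS\| W\|.
\end{equation}

As in \cite{Ne}, we use the differential equations provided by the centre of $\mathfrak{U}$. For $\lambda \in \C$, the row determinant of the matrix $(E_{ij} + (i - 2 - \lambda)\delta_{ij})$ is the Capelli element \cite{HU}. It is central and acts on $\pi$ by $\prod_i(\mu_i - \lambda)$. Put $\mathsf{L}_i = L_{ii} + i - 2 - \lambda$ and $\kappa = 2\pi\sqrt{-1}$. Expanding the determinant and using \eqref{left}, we obtain
\begin{equation}\label{capelli}
\bigl(\mathsf{L}_1\mathsf{L}_2\mathsf{L}_3 - \kappa\mathsf{L}_1L_{32} - \kappa\mathsf{L}_3L_{21} + \kappa^2L_{31}\bigr)W = \prod_{i=1}^3(\mu_i - \lambda)\, W.
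\end{equation}

We restrict this identity to the matrices $h = t\bar{u}(x, 0, 0)$. Say that a function of $h$ has \emph{size} $Y$ if it equals $Yt^{\mu_0}b(t_1, t_2, Hx)$, where $b$ is supported in a fixed compact subset of $\R_{>0}^2 \times \R$ and each derivative of $b$ is $O(1)$. By \eqref{fields}, $L_{ii} - \mu_{0, i}$ preserves the size and $L_{21}$ multiplies it by $H$. The coefficient of $\lambda$ in \eqref{capelli} gives
$$\kappa L_{32}W = \sum_{i < j}\bigl((L_{ii} + i - 2)(L_{jj} + j - 2) - \mu_i\mu_j\bigr)W - \kappa L_{21}W.$$
Since $\mu_{0, i}\mu_{0, j} - \mu_i\mu_j \ll TV$, the function $L_{32}W$ has size $H$. Now take $\lambda = \mu_{0, 1}$. Then $\mathsf{L}_1, \mathsf{L}_2, \mathsf{L}_3$ multiply the size by $1, T, S$ respectively, and $\prod_i(\mu_i - \lambda) \ll VTS$. Hence $L_{31}W$ has size $HS$ by \eqref{capelli}. Finally,
$$E_{31}W(h) = t_1^{-1}L_{31}W(h), \qquad E_{32}W(h) = t_2^{-1}L_{32}W(h) - xt_1^{-1}L_{31}W(h).$$
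These matrices $h$ represent almost all of $u_1(\R)\bs {\rm GL}_2(\R)$, and $x \ll 1/H$ on the support. This proves \eqref{invariance}.

By \eqref{invariance} and unitarity, there is an absolute constant $\eta > 0$ such that
$$\| \pi(\bar{u}(0, y, z))W - W\| \leq \tfrac{1}{2}\| W\| \qquad \text{for } |y| \leq \eta/H,\ |z| \leq \eta/(HS).$$
For $u \in U_P$ and $h \in {\rm GL}_2(\R)$ we define
$$f_0(uh\bar{u}(0, y, z)) = \psi(u)|\det h|\, W_0(h)\beta(Hy/\eta)\beta(HSz/\eta),$$
and we put $f_0 = 0$ outside this open cell. The function $f_0$ does not depend on $\pi$. The measure on $U\bs G$ is a constant multiple of $|\det h|^{-1}dh\, dy\, dz$, so
$$\Bigl|\int_{U\bs G}W\bar{f}_0\Bigr| \gg \frac{\| W\|^2}{H^2S}, \qquad \int_{U\bs G}|f_0|^2 \asymp \frac{1}{H^3S}.$$
Let $\mathbf{t} = D^{-1/3}\diag(HS, H, 1)$ and $f(g) = c_0f_0(g\mathbf{t}^{-1})$, where $c_0 \asymp (H^3S)^{1/2} \leq H^2$ makes the norm equal to $1$. Then a) holds for the vector $\pi(\mathbf{t}^{-1})W$.

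The function $f$ has the form
\begin{equation}\label{shape}
f(\mathbf{t}\, u\, t\bar{u}(x, y, z)) = c_0\, e(Su_{12} + Hu_{23})\, t^{\mu_0}\, b(t_1, t_2, Hx/S, y, z) \qquad (u \in U)
\end{equation}
with a fixed $b \in C_c^{\infty}(\R_{>0}^2 \times \R^3)$. On its support, $p = t\bar{u}(x, y, z)$ lies in a fixed compact set. Hence $|v| \asymp |v(\mathbf{t})|$ and $|w| \asymp |w(\mathbf{t})|$, which is b).

For c), consider the class of all functions of the form \eqref{shape} in which $b$ has the same support and each derivative of $b$ is $O(1)$. Put $\lambda = \mu_{0, 1}$ and $(\theta_1, \theta_2, \theta_3) = (S, H, S)$. We claim that the operators $\theta_i^{-1}(E_{ij} - \lambda\delta_{ij})$ preserve this class. Right derivatives commute with left translations, so it suffices to evaluate their action on $F(g) = f(\mathbf{t}g)$ at $g = p$. There it equals
$$\sum_{k, l}\frac{\theta_kp_{ki}}{\theta_i}(p^{-1})_{jl}\cdot\frac{(L_{kl} - \lambda\delta_{kl})F(p)}{\theta_k}.$$
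The coefficients $\theta_kp_{ki}/\theta_i$ and $(p^{-1})_{jl}$ have bounded derivatives as functions of $(t_1, t_2, Hx/S, y, z)$. Indeed, the only non-zero coefficient with $\theta_k > \theta_i$ is $\theta_2p_{21}/\theta_1 = t_2Hx/S$. The last factor has the required form by \eqref{fields} if $k \geq l$. For $k < l$ we use that $L_{12}, L_{23}, L_{13}$ multiply $F$ by $\kappa S$, $\kappa H$, $0$. This proves the claim. By the last assertion of Lemma \ref{cubic}, the operators $D^{-1}\cD_{\alpha}$ and $D^{-1}\cD_{\alpha}^{\ast}$ preserve the class. So does $H^{-1}E_{ij}$, because $|\lambda| \leq H$. \hfill $\square$

\section{The spectral large sieve}

In view of Section \ref{eis} it remains to treat the cusp forms. Let $Z = 2TN$. We may assume that $\| a\|_2 = 1$ and that $a$ is supported on $n \sim N_1$, $m \sim N_2$ with $N_1N_2 \leq N$. Since $\overline{A_{\pi}(n, m)} = A_{\pi}(m, n)$, we may also assume that $N_2 \leq N_1$. Let $\mathcal{S}$ be the left hand side of Theorem \ref{thm2}.

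With $f$ as in Lemma \ref{test} we put
$$f_{n, m}(g) = \frac{f(\mathbf{d}_{n, m}g)}{nm}, \qquad \mathcal{P}(g) = \sum_{n, m}\overline{a_{n, m}}\sum_{\gamma \in U(\Z)\bs \Gamma}f_{n, m}(\gamma g).$$
Each $f_{n, m}$ has norm $1$ in $L^2(U\bs G)$. By Lemma \ref{test}b), all of them are supported in the union of $O(1)$ regions $\cR(r, s)$ with
\begin{equation}\label{rs}
\begin{gathered}
r \asymp \Bigl(\frac{N_1N_2^2}{D}\Bigr)^{1/3}, \qquad s \asymp \frac{(N_1^2N_2D)^{1/3}}{HS}, \\ \text{so that} \qquad rs \asymp \frac{N_1N_2}{HS}, \qquad \frac{r^2}{s} \asymp \frac{N_2}{H}.
\end{gathered}
\end{equation}
The function $\mathcal{P}$ is smooth and compactly supported on $\Gamma\bs G$. At a given point, at most $Z^{O(1)}$ of its terms are non-zero. Indeed, if there is such a term, then by \eqref{iwasawa} neither $\Z^3g$ nor its dual has a non-zero vector shorter than $Z^{-O(1)}$. Moreover, the coset of $\gamma$ is determined by the two lattice vectors $v(\gamma g)$ and $w(\gamma g)$, which have length $Z^{O(1)}$.

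Let $\phi$ be the orthogonal projection of $\mathcal{P}$ onto the cuspidal subspace of $L^2(\Gamma\bs G)$. The projection commutes with right derivatives. The sup-norm of a smooth cuspidal vector is bounded by an $L^2$-Sobolev norm of fixed order, by the Sobolev inequality and the decay of cuspidal functions on Siegel sets \cite[I.2.10]{MW}. Hence Lemma \ref{test}c) shows that, for an absolute constant $B$, the function $\phi$ is admissible and
\begin{equation}\label{sup}
\| \cD\phi\|_{\infty} \ll_j Z^BD^j
\end{equation}
for every product $\cD$ of $j$ of the elements $\cD_{\alpha}, \cD^{\ast}_{\alpha}$.

For cuspidal $\pi \in \cB$ let $\phi^{\pi} \in \pi$ correspond to the function $W$ in Lemma \ref{test}a). Unfolding and \eqref{hecke} give
$$\langle\phi^{\pi}, \phi\rangle = \langle\phi^{\pi}, \mathcal{P}\rangle = \sum_{n, m}a_{n, m}A_{\pi}(n, m)\int_{U\bs G}W\bar{f}.$$
By Bessel's inequality and (i), we have $\mathcal{S} \ll D\| \phi\|_2^2$. On the other hand,
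$$\| \phi\|_2^2 = \langle\phi, \mathcal{P}\rangle = \sum_{n, m}a_{n, m}\int_{U\bs G}\phi_{n, m}\overline{f_{n, m}} \ll \mathcal{I}(r, s)^{1/2}$$
with $M = N_2$, for some $r, s$ as in \eqref{rs}. Consequently, for any $\Delta \geq 1$,
\begin{equation}\label{reduction}
\mathcal{I}(r, s) \pl \Delta\| \phi\|_2^2 \quad \text{implies} \quad \mathcal{S} \ll Z^{\varepsilon}D\Delta.
\end{equation}

\textbf{Proof of Theorem \ref{thm1}.} We apply Proposition \ref{farey} with $\rho = r^{1/2} + r/s + s \asymp r/s + s$, so that its second term is absent. By \eqref{reduction} and \eqref{rs},
$$\mathcal{S} \ll Z^{\varepsilon}D\Bigl(1 + rs + \frac{r^2}{s} + \frac{r^3}{N_2}\Bigr) \ll Z^{\varepsilon}(D + HN + HSN_2).$$
Since $N_2 \leq N^{1/2}$ and $S \leq H$, we have $HSN_2 \leq (D\cdot HN)^{1/2} \leq D + HN$. \hfill $\square$\\

\textbf{Proof of Theorem \ref{thm2}.} We apply Lemma \ref{cubic} $j$ times and use \eqref{parseval} (with equality for $\phi$) and \eqref{sup}. This gives
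$$\int_{\Gamma\bs G}(\Theta_{\sigma} + \Theta'_{\sigma})|\phi|^2 \ll_j Z^{2B}\sigma^3(D\sigma^3)^{2j}$$
for all $\sigma > 0$ and $j \geq 0$. Let $\sigma_1 = Z^{-\varepsilon}D^{-1/3}$. The bound for $\Theta_{\sigma}$ shows that the range $\sigma \leq \sigma_1$ in Proposition \ref{farey} is negligible. The bound for $\Theta'_{\sigma}$, summed over dyadic $\sigma \leq \sigma_1$, shows that the integral of $\ell^{-1}|\phi|^2$ over $\{\ell \leq \sigma_1\}$ is negligible. By Lemma \ref{count}b) we conclude that
$$\int_{\Gamma\bs G}\Theta_{\sigma}|\phi|^2 \pl (1 + D^{1/3}\sigma^2 + \sigma^3)\| \phi\|_2^2$$
in the remaining range. With $\sigma_0 = r/\rho \leq r^{1/2}$, Proposition \ref{farey} thus allows us to take
$$\Delta = 1 + r\rho + \frac{r^3}{N_2} + D^{1/3}\sigma_0^2 + \frac{D^{1/3}r^2}{N_2}(1 + \sigma_0)$$
in \eqref{reduction}. Here we used $\sigma_0^3 \leq r\rho$ and $r^2\sigma_0^2 \leq r^3$. We choose $\rho = r^{1/2} + r/s + N_1^{1/3}$, so that $\sigma_0 \ll N_2^{2/3}D^{-1/3}$. By \eqref{rs},
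\begin{align*}
D\Delta \ll{} & D + D^{1/2}N_1^{1/2}N_2 + HSN_2 + (DN)^{2/3} + N\\
& + D^{2/3}N_2^{4/3} + D^{2/3}N_1^{2/3}N_2^{1/3} + D^{1/3}N_1^{2/3}N_2.
\end{align*}
Since $N_2 \leq N_1$ and $HS \leq D^{2/3}$, this is
$$\ll D + N + (DN)^{2/3} + D^{1/2}N^{3/4} + D^{1/3}N^{5/6}.$$
The last two terms are weighted geometric means of $(DN)^{2/3}$ and $N$. \hfill $\square$\\

\textbf{Proof of Corollary \ref{cor}.} As $n$ and $n + 1$ are coprime, we have $\lambda_{\pi}(n)\overline{\lambda_{\pi}(n + 1)} = A_{\pi}(n, n + 1)$. We apply Theorems \ref{thm1} and \ref{thm2} with $\mu_0 = 0$, $V = T$ and $N = 2X^2$ to the characteristic function of the pairs $(n, n + 1)$ with $n \leq X$, and we remove the weights by \eqref{weights}. For $X \leq T^5$ the term $N$ is dominated by $(DN)^{2/3}$. \hfill $\square$

\end{document}
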